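\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Hp}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ma}{\mathbf a}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Smooth Hopf solitons]{On the existence of smooth Hopf solitons in the Faddeev--Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Skyrme model with target $\Sp$ was proposed by Faddeev as a theory of solitons carrying a Hopf invariant. Such solitons have been constructed as minimizers in Sobolev classes, and their regularity is a well-known open problem. We prove that, for every integer $Q$ with $|Q|$ sufficiently large, the field equations have a real analytic static solution on $\R^3$ with finite energy and Hopf invariant $Q$. It minimizes the energy in an axially symmetric class. For every $Q\neq0$, we show that the symmetric minimizer exists, is continuous, and is analytic away from the axis.
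\end{abstract}

\subjclass[2020]{35B65, 35J50, 58E15, 81T13}
\keywords{Skyrme model, Faddeev model, Hopf solitons, regularity.}
\maketitle

\section{Introduction}
For maps $U:\R^{d+1}\to\Sp\subset\R^3$, the Skyrme Lagrangian is
\begin{equation}\label{L}
L=-\frac12S^\mu_\mu+\frac{\alpha^2}4\left(S^{\mu\nu}S_{\mu\nu}-S^\mu_\mu S^\nu_\nu\right)-V(U),\qquad S_{\mu\nu}=\partial_\mu U\cdot\partial_\nu U .
\end{equation}
Skyrme \cite{Sk} introduced the quartic term, for the target $\mathbb S^3$, to keep solitons from collapsing. By scaling, we take $\alpha=1$. The case $d=2$ is the baby Skyrme model. The case $d=3$, $V=0$ is the Faddeev model \cite{FN}, whose static fields have the energy
\begin{equation}\label{E}
E(U)=\int_{\R^3}\frac12|\nabla U|^2+\frac14\sum_{i,j}F_{ij}^2,\qquad F_{ij}=U\cdot(\partial_iU\times\partial_jU),
\end{equation}
and obey the quasilinear system
\begin{equation}\label{EL}
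\Delta U+|\nabla U|^2U+\sum_{i,j}(\partial_iF_{ij})\,\partial_jU\times U=0 .
\end{equation}
A continuous map which tends to $n=(0,0,1)$ at infinity has a Hopf invariant $Q\in\pi_3(\Sp)=\mathbb Z$. Finite energy solutions of \eqref{EL} with $Q\ne0$ are called \emph{Hopf solitons}.

The regularity of solutions is one of the basic open questions about these models \cite{LY07}. It is understood when symmetry leaves a single spatial variable. For equivariant solutions with $d=2$, Geba and da Silva \cite{GS} proved that energy does not concentrate, and global regularity was then obtained in \cite{Cr,GG}. For corotational maps into $\mathbb S^3$, Li \cite{Li} proved global regularity and Jeong \cite{Je} proved soliton resolution.

Hopf solitons admit no such reduction, and already their static theory is incomplete. They have been computed numerically since \cite{FN,GH,BS}. Lin and Yang \cite{LY04} proved that \eqref{E} has Sobolev minimizers for infinitely many values of $Q$, but these are not known to be smooth. To our knowledge, no classical finite energy solution of \eqref{EL} on $\R^3$ with $Q\neq0$ has been shown to exist.

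The obstacle is that the energy is polyconvex but not convex, and that its growth is faster than its coercivity. General theory gives at best regularity almost everywhere \cite{Ev}. For the planar model $\int|Du|^2+(\det Du)^2$, Fusco and Hutchinson \cite{FH} obtained partial regularity and continuity. Guerra and Tione \cite{GT} recently showed that planar minimizers of smooth strongly polyconvex integrals can be singular. Thus a proof of smoothness has to use the particular form of \eqref{L}.

In this article we construct real analytic Hopf solitons for all large $|Q|$. Axial symmetry turns \eqref{E} into a planar Skyrme functional on a half-plane, with variable coefficients that degenerate on the axis. We prove that minimizers of such functionals are smooth at all interior points. We then show that, for large $|Q|$, the field decays so fast toward the axis that the axis is removable.

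Our starting point is an observation of Bauman, Owen, and Phillips \cite{BOP} in planar elasticity: for smooth solutions, a certain function of the gradient satisfies a maximum principle. To apply this to minimizers not yet known to be smooth, we approximate the energy by integrands which are convex at infinity and retain the maximum principle. To handle variable coefficients, we use a weighted differential identity in which their effects stay in divergence form.

\section{Preliminaries}
Let $(r,\varphi,z)$ be cylindrical coordinates and $\Hp=\{(r,z):r>0\}$. For an integer $k\geq1$, we consider maps
\begin{equation}\label{ans}
U(r,\varphi,z)=\mathcal R_{k\varphi}\,v(r,z),\qquad v:\Hp\to\Sp,
\end{equation}
where $\mathcal R_\varphi$ is the rotation about $n$. Let $\theta\in[0,\pi]$ be the angle between $v$ and $n$, and put $f=1-\cos\theta$ and $J=v\cdot(v_r\times v_z)$. Then $E(U)=2\pi\E(v)$, with
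\begin{equation}\label{red}
\E(v)=\int_\Hp\ee\,dr\,dz,\qquad \ee=\frac r2\left(|\nabla v|^2+J^2\right)+\frac{k^2}{2r}\left(\sin^2\theta+|\nabla f|^2\right).
\end{equation}
We denote by $\mathcal X_k$ the set of $v\in H^1_{\rm loc}(\Hp;\Sp)$ such that $\E(v)<\infty$ and $f(r,z)\to0$ as $r\to0$, for a.e.\ $z$.

Since $\int_{\Sp}\sin\theta=\pi^2$, we can fix a small $\tau_0>0$ and a continuous function $\chi$ on $\Sp$ such that
\[
\int_{\Sp}\chi=1,\qquad 0\le\chi\le1.03\,\pi^{-2}\sin\theta,\qquad \chi=0\ \text{ on }\{f\le2\tau_0\}.
\]
We set $\deg(v;D)=\int_D\chi(v)J$ and $\deg v=\deg(v;\Hp)$. Our main result is the following.

\begin{thm}\label{main}
For every $k\ge1$, $\E$ attains its minimum on $\{v\in\mathcal X_k:\deg v=1\}$. Let $v$ be any minimizer and define $U$ by \eqref{ans}.\emph{(i)} $U$ is continuous on $\R^3$, tends to $n$ at infinity, and has Hopf invariant $\pm k$. Away from the axis, it is real analytic and solves \eqref{EL}.

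\emph{(ii)} There is an absolute constant $k_0$ such that, if $k\geq k_0$, then $U$ is a real analytic solution of \eqref{EL} on all of $\R^3$.
\end{thm}

A reflection of $\R^3$ reverses the Hopf invariant. Hence smooth Hopf solitons exist for every $Q$ with $|Q|\geq k_0$.

\begin{rem}
For $k<k_0$ we do not settle smoothness on the axis, and we do not compute $k_0$. The solutions have energy comparable to $k$, while the infimum without symmetry is comparable to $k^{3/4}$ \cite{LY04}. For large $k$ they are therefore not absolute minimizers. We make no claim about their stability.
\end{rem}

We first collect some elementary properties of $\mathcal X_k$.

\begin{prop}\label{elem}
Let $v\in\mathcal X_k$ and $\E=\E(v)$.

\emph{(i)} On almost every vertical or horizontal line in $\Hp$, we have $\sup f\le k^{-1}\int\ee$, the integral being taken along the line. Moreover, $\sup f\to0$ along a sequence of vertical lines approaching the axis.

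\emph{(ii)} For every $s>0$,
\[
\int_\Hp\chi(v)|J|\le\frac{1.03\,\E}{2\pi^2k},\qquad
\int_{r<s}\chi(v)|J|\lesssim\frac{s^{1/2}\E^{3/2}}{k^2},\qquad
\int_{r>s}\chi(v)|J|\lesssim\frac{\E}{s}.
\]

\emph{(iii)} $\deg(v;D)$ is an integer if $D=\Hp$, or if $D$ is cut out of $\Hp$ by one or two parallel lines as in \emph{(i)} on which $f\le\tau_0$.
\end{prop}

\begin{proof}
Let $\Gamma(t)=\int_0^t\sqrt{s(2-s)}\,ds$. Pairing the terms in \eqref{red} gives
\[
k|\nabla f|\le\ee,\qquad k^2|\nabla\Gamma(f)|\le r\ee,\qquad 2k\sin\theta\,|J|\le\ee,\qquad r|J|\le\ee .
\]
Integration from the axis also gives
\begin{equation}\label{trace}
\|f(r,\cdot)\|_{L^2(\R)}^2\le r^2k^{-2}\E .
\end{equation}
So $\inf f=0$ on almost every line, and the first two inequalities imply (i), because $\liminf_{r\to0}r\int\ee\,dz=0$. The other two give the first and third bounds in (ii).

By Fubini's theorem, $\int\Gamma(f)r^{-2}\le\int|\partial_r\Gamma(f)|r^{-1}\le k^{-2}\E$. The Sobolev inequality then yields
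\[
\|\Gamma(f)/r\|_{L^2}\lesssim\|\nabla(\Gamma(f)/r)\|_{L^1}\le2k^{-2}\E.
\]
Consequently $\int_{\{f>\tau_0,\,r<s\}}r^{-1}\lesssim sk^{-4}\E^2$. The second bound in (ii) follows from Cauchy--Schwarz and $\int rJ^2\le2\E$.

On a rectangle compactly contained in $\Hp$ with $f\le\tau_0$ on its sides, $\deg(v;\cdot)$ is the integer degree of an $H^1$ map \cite{BN}. By (i), such rectangles exhaust $D$, which proves (iii).
\end{proof}

Next, we describe the planar functionals. Let $\Omega\subset\R^2$ be open. Let $\omega(x)>0$ and $V(x,y)$ be smooth, and let $G(x,\cdot)$ be a smooth family of Riemannian metrics on $\Sp$. For $v:\Omega\to\Sp$, put
\[
e=\frac12\sum_iG(x,v)(\partial_iv,\partial_iv),\qquad I=\omega(x)\,v\cdot(\partial_1v\times\partial_2v),
\]
\begin{equation}\label{F}
\F(v)=\int\omega^{-1}\left(e+\tfrac12I^2\right)+V(x,v)\,dx .
\end{equation}
The energy \eqref{red} has this form, with $\omega=r$, $G=r^2g_{\Sp}+k^2df^2$, and $V=k^2\sin^2\theta/(2r)$. We call $v$ a \emph{local minimizer} if every point is the center of a disc on which $\F(v)$ is finite and minimal among $H^1$ maps with the same trace.

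\begin{thm}\label{planar}
Every local minimizer of \eqref{F} is smooth.
\end{thm}

The choice $\omega=1$, $G=g_{\Sp}$ covers the static solitons of the $2+1$ dimensional model \eqref{L} obtained by minimization, such as those in \cite{LY2d}.

We have $I=\kappa(x,v)\det_GDv$, where $\kappa>0$ is smooth and the determinant is taken in $G$-orthonormal frames. Multiplying $\F$ by a constant $c$ replaces $(\omega,G,\kappa)$ by $(c\omega,c^2G,\kappa/c)$. We may therefore assume locally that $\kappa\le1$, so that $|I|\le e$.

We let $K$ bound $\partial_yV$ and the $C^2$ norms, in fixed charts, of $\omega$, $G$, the area density of the target, and their inverses. In Propositions \ref{diff} and \ref{grad} and in Subsection \ref{ss:lip}, the target may equally be a coordinate disc with a smooth area form.

We will use the following classical theorem \cite[Chapter 6]{Mo}:
\begin{itemize}
\item[(M)] A $C^1$ weak solution of the Euler--Lagrange system of a smooth integrand satisfying the strict Legendre--Hadamard condition is smooth. It is analytic if the integrand is.
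\end{itemize}

We now embed $e+I^2/2$ in a family of integrands. A pair $(h,\lambda)$ of smooth functions is \emph{admissible} if:
\begin{itemize}
\item $h$ is even, $h(0)=0$, $0\le h''\le1$, and $h''$ is nonincreasing on $[0,\infty)$;
\item $\lambda:[0,\infty)\to[1,\infty)$ is bounded, nondecreasing, equal to $1$ near $0$, and $s\lambda'(s)\le\lambda(s)$.
\end{itemize}
Put $\rho_s(I)=\int_0^Iy\,h''(\lambda(s)y)\,dy$ and $A(s)=\int_0^st\lambda'(t)\,dt$. Since $\rho_s(I)\geq0$ is nonincreasing in $s$, the equation
\[
Z=e+\rho_Z(I)
\]
defines a smooth function $Z(e,I)$. We set
\begin{equation}\label{W}
W(e,I)=\max_{s\ge0}\left\{\lambda(s)e+\frac{h(\lambda(s)I)}{\lambda(s)}-A(s)\right\}.
\end{equation}
The $s$-derivative of the bracket is $\lambda'(s)(e+\rho_s(I)-s)$. Thus the maximum is attained at $s=Z$, and $W$ is smooth. Also, $W-e$ is convex in $(e,I)$ and nondecreasing in $e$.

From now on, $\lambda$, $\gamma=\lambda'/\lambda$, and $\rho$ are evaluated at $s=Z$, and we write
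\[
\eta=h''(\lambda I),\qquad D=2\rho-\eta I^2.
\]
Direct differentiation and the monotonicity of $h''$ give
\begin{equation}\label{ids}
\begin{gathered}
dW=\lambda\,de+h'(\lambda I)\,dI,\qquad (1+\gamma D)\,dZ=de+\eta I\,dI,\\
0\le D\le2\rho\le 2Z,\qquad\gamma Z\le1,\qquad e\le Z\le e+h(I)\le W .
\end{gathered}
\end{equation}
We let $\F_W$ be the functional \eqref{F} with $W(e,I)$ in place of $e+I^2/2$. The pair $(y^2/2,1)$ gives $W=Z=e+I^2/2$.

\begin{prop}\label{diff}
Let $v$ be a smooth critical point of $\F_W$. On $\{e\geq1\}$ we have
\begin{equation}\label{key}
\dv\left(\frac{\ma\nabla Z}{e}+X\right)\ge-C\,\frac{|\nabla Z|^2}{e^2}-C\left(1+\frac{I^2}e\right),
\end{equation}
where $\ma$ and $X$ are smooth, $\Id\le\ma\le3\,\Id$, $|X|\le C$, and $C$ depends only on $K$.

If all coefficients are constant and $V=0$, then \eqref{key} holds on $\{e>0\}$ without $X$ and without the last term. In that case, $v$ is affine on any connected open set on which $Z$ is a positive constant.
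\end{prop}

\begin{proof}
Write $v_i=\partial_iv$. Give $v^*T\Sp$ the metric $G(x,v(x))$ and the metric connection
\[
\nabla_i\phi=\partial_i\phi+\Gamma_G(v_i,\phi)+\tfrac12G^{-1}(\partial_{x_i}G)\phi,
\]
where $\Gamma_G$ are the Christoffel symbols of $G(x,\cdot)$. Then $\nabla_1v_2-\nabla_2v_1=O(\sqrt e)$, and the curvature is $O(\sqrt e+|I|)$. The vector field
\[
Y=\big(\langle v_2,\nabla_2v_1\rangle-\langle v_1,\nabla_2v_2\rangle,\ \langle v_1,\nabla_1v_2\rangle-\langle v_2,\nabla_1v_1\rangle\big)
\]
is covariant under rotations of the domain and satisfies
\[
\dv Y=2\langle\nabla_1v_2,\nabla_2v_1\rangle-2\langle\nabla_1v_1,\nabla_2v_2\rangle+O(e+I^2).
\]

At a given point, rotate the coordinates so that $v_1=a\epsilon_1$ and $v_2=b\epsilon_2$, with $a,b\in\R$ and $(\epsilon_1,\epsilon_2)$ an oriented orthonormal frame. Then $2e=a^2+b^2$ and $I=\kappa ab$. Put
\[
p=\langle\nabla_1v_1,\epsilon_1\rangle,\quad q=\langle\nabla_1v_2,\epsilon_2\rangle,\quad p'=\langle\nabla_2v_2,\epsilon_1\rangle,\quad q'=\langle\nabla_2v_1,\epsilon_2\rangle,
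\]
\[
s=aq-bp,\qquad s'=aq'+bp'.
\]
We have $\partial_1e=ap+bq$ and $Y_1=bq'-ap'$, so that $2e(qq'-pp')-Y_1\partial_1e=ss'$. If bars denote the quantities obtained by exchanging the indices $1$ and $2$, it follows that
\begin{equation}\label{null}
e^2\dv(Y/e)=ss'+\bar s\bar s'+O(e^2+eI^2).
\end{equation}

The $\epsilon_1$-component of the Euler--Lagrange equation is
\[
\sum_i\langle\nabla_i(\lambda v_i),\epsilon_1\rangle+\kappa b\,\partial_1\big(h'(\lambda I)\big)=O(\lambda\sqrt e).
\]
With $\tilde\eta=\kappa^2\eta\le1$, this reads
\begin{equation}\label{tension}
p+p'=-\kappa\eta b\,\partial_1I-\gamma a(1+\tilde\eta b^2)\,\partial_1Z+O(\sqrt e).
\end{equation}
Since $q'-q=O(\sqrt e)$, we deduce from \eqref{ids} that
\[
Y_1=\partial_1e-a(p+p')+O(e)=\big(1+\gamma(a^2+2\rho)\big)\partial_1Z+O(e).
\]
Hence $Y=\ma\nabla Z+O(e)$, where $\ma_{ij}=(1+2\gamma\rho)\delta_{ij}+\gamma\langle v_i,v_j\rangle$. We have $\ma\le3\,\Id$ because $\gamma(2e+2\rho)\le2$. We define $X=(Y-\ma\nabla Z)/e$.

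It remains to bound $ss'$ from below. We have $\kappa^{-1}\partial_1I=bp+aq+R_0$, where $R_0=ab\,\partial_1\log\kappa=O(|I|(1+|a|))$. We also have the algebraic identity
\[
e(bp+aq)=ab\,\partial_1e+\tfrac12(a^2-b^2)s.
\]
Setting $T=e+\eta I^2\le2Z$ and using \eqref{ids}, we find
\begin{equation}\label{dI}
T\kappa^{-1}\partial_1I=ab(1+\gamma D)\,\partial_1Z+\tfrac12(a^2-b^2)s+eR_0 .
\end{equation}
Insert \eqref{tension} and \eqref{dI} in $s'=s+b(p+p')+a(q'-q)$. The result is $s'=\beta s-\vartheta\,\partial_1Z+R$, where
\[
\beta=\frac{e(1+\tilde\eta b^2)}T,\qquad
\vartheta=ab\left(\frac{\tilde\eta b^2(1+\gamma D)}T+\gamma(1+\tilde\eta b^2)\right),\qquad |R|\le Ce+\beta|R_0| .
\]
Here $\beta\ge1/2$, and $\beta(1+a^2)\le5e$ when $e\geq1$. Thus $R^2\le C\beta(e^2+eI^2)$. Furthermore, $\vartheta^2\le C\beta$, because $\gamma D\le2$ and
\[
\frac{(\tilde\eta ab^3)^2}{\beta T^2}=\frac{\tilde\eta b^2}{1+\tilde\eta b^2}\cdot\frac{b^2}e\cdot\frac{\eta I^2}T\le2,\qquad
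\frac{\gamma^2a^2b^2(1+\tilde\eta b^2)^2}\beta\le\gamma^2T(e+2\eta I^2)\le8 .
\]
Therefore $ss'\ge\frac14s^2-C|\nabla Z|^2-C(e^2+eI^2)$. The same holds for $\bar s\bar s'$, and \eqref{null} gives \eqref{key}.

With constant coefficients and $V=0$, all the error terms vanish. If in addition $Z$ is constant, then $Y=0$, so $s=\bar s=0$. By \eqref{dI} and \eqref{ids}, $\nabla I=\nabla e=0$. Now $ap+bq=aq-bp=0$ gives $p=q=0$, and then $p'=q'=0$. The same is true of the barred quantities, so $D^2v=0$.
\end{proof}

\section{Main argument}
The first three subsections prove Theorem \ref{planar}. We bound the gradient of smooth solutions uniformly in $(h,\lambda)$, show that Lipschitz minimizers are smooth, and construct approximating problems whose minimizers are Lipschitz. The last two subsections prove Theorem \ref{main}.

\subsection{A gradient bound for smooth solutions}
The next proof combines Domar's method for subharmonic functions \cite{Do} with the level set argument of Talenti \cite{Ta}.

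\begin{prop}\label{grad}
There is $\varepsilon_0=\varepsilon_0(K)>0$ with the following property. If $v$ is a smooth critical point of $\F_W$ in $B_R$, with $R\le1$ and $\int_{B_R}Z\le\varepsilon_0$, then $Z\le C(K,R)$ in $B_{R/2}$. The constants do not depend on $(h,\lambda)$.
\end{prop}

\begin{proof}
Define $\sigma(t)$ by $\sigma+\rho_t(\sigma)=t$. Since $|I|\le e$, we have $|I|\le\sigma(t)\le e$ wherever $Z=t$. For $t\ge2$, \eqref{ids} gives $\sqrt t/2\le\sigma(t)\le t$ and $0<\sigma'\le3$.

Let $R/2<R_1<R$, and suppose that $t=\max_{\overline B_{R_1}}Z$ is large in terms of $R$. Write $\sigma=\sigma(t)$ and
\[
\mathcal D=\{x\in B_{R_1}:Z>t-\sigma/4\},\qquad m=\int_{\mathcal D}Z .
\]
On $\mathcal D$ we have $\sigma/4\le e\le t\le4\sigma^2$ and $|I|\le\sigma$. Also $|\mathcal D|\lesssim m/t$. We claim that, for constants $c_0,C_1>0$ depending on $K$,
\begin{equation}\label{step}
\max_{\overline B_{R_1-d}}Z\le t-c_0\sigma,\qquad d=C_1\left(m^{1/2}(t\sigma)^{-1/4}+mt^{-1/2}\right),
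\end{equation}
provided that $R_1-d\ge R/2$.

Let $\Phi=\exp(N(Z-t)/\sigma)$ and $w=(\Phi-\exp(-N/4))_+$, with $N\ge4$. Multiply the vector field in \eqref{key} by $N\Phi/\sigma$ and take the divergence. The new term is $N^2\Phi\sigma^{-2}(e^{-1}\ma\nabla Z+X)\cdot\nabla Z$. For $N=N(K)$ large, it absorbs the gradient term in \eqref{key}, at the cost of a source $O(e/\sigma^2)=O(1)$. We obtain
\begin{equation}\label{weq}
\dv\left(e^{-1}\ma\nabla w+X'\right)\ge-C\quad\text{in }\mathcal D,\qquad |X'|\le C/\sigma .
\end{equation}
Test \eqref{weq} with $w\zeta^2$, where $\zeta$ is a cutoff between $B_{R_1-d/2}$ and $B_{R_1}$. This gives $\int e^{-1}|\nabla w|^2\zeta^2\lesssim|\mathcal D|(\sigma^{-1}d^{-2}+1)$. As $\int_{\mathcal D}e\le m$, it follows that
\[
\int_{B_{R_1-d/2}}\left(|\nabla w|+\frac wR\right)\lesssim m\left((t\sigma)^{-1/2}d^{-1}+t^{-1/2}\right).
\]
If $C_1$ is large, there is consequently a radius $R_2\in(R_1-d,R_1-d/2)$ with $w\le1/4$ on $\partial B_{R_2}$.

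For almost every $s\in(1/4,\max_{B_{R_2}}w)$, the set $\mathcal D_s=B_{R_2}\cap\{w>s\}$ is smooth and compactly contained in $B_{R_2}$. If $\ell_s$ is its perimeter, then \eqref{weq} implies
\[
\int_{\partial\mathcal D_s}e^{-1}|\nabla w|\lesssim|\mathcal D_s|+\ell_s/\sigma.
\]
By Cauchy--Schwarz and the isoperimetric inequality $4\pi|\mathcal D_s|\le\ell_s^2$,
\[
1\lesssim\left(1+\sigma^{-1}|\mathcal D_s|^{-1/2}\right)\int_{\partial\mathcal D_s}\frac e{|\nabla w|}.
\]
We integrate in $s$, using the coarea formula and, for the second term, $e\le t$. This yields
\[
\max_{B_{R_2}}w-\tfrac14\lesssim m+t\sigma^{-1}|\mathcal D|^{1/2}\lesssim m+m^{1/2}.
\]
For small $\varepsilon_0$ we get $w\le1/2$, hence $\Phi\le0.9$, in $B_{R_2}$. This proves \eqref{step}.

Now iterate \eqref{step}, starting from the radius $3R/4$, for as long as the successive maxima $t_i$ exceed a threshold $t_*$. We have $t_{i+1}\le t_i-c_0\sigma_i$, and $\sigma$ varies by a factor of at most $4$ on $(t_i-\sigma_i/4,t_i]$. These intervals therefore have bounded overlap, and $\sum m_i\lesssim\varepsilon_0$. Moreover,
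\[
\sum_i(t_i\sigma_i)^{-1/2}\lesssim\sum_i\sigma_it_i^{-5/4}\lesssim\int_{t_*/2}^\infty t^{-5/4}\,dt .
\]
By Cauchy--Schwarz, $\sum d_i\lesssim t_*^{-1/8}$, which is less than $R/4$ for large $t_*$. So the iteration stops before the radius reaches $R/2$, and $Z\le t_*$ in $B_{R/2}$.
\end{proof}

\subsection{Smoothness of Lipschitz minimizers}\label{ss:lip}
Fix $(h,\lambda)$. Freezing $(x,y)$ in a chart produces an integrand
\[
W_0(F)=\omega_0^{-1}W\left(\tfrac12|\Theta F|^2,\kappa_0\det\Theta F\right),\qquad F\in\R^{2\times2},
\]
with $\Theta$ a constant matrix. For given $K$, these integrands lie in a compact subset of $C^\infty_{\rm loc}$, and $W_0-c|F|^2$ is a convex function of $(F,\det F)$ for a uniform $c>0$.

For $L\ge1$, we call $w$ an \emph{$(L,\nu)$-minimizer} in a disc $B$ if $\|Dw\|_\infty\le L$ and
\[
\avg_BW_0(Dw)\le\avg_BW_0(Dw')+\nu
\]
whenever $w'-w$ has compact support in $B$ and $\|Dw'\|_\infty<4L$. We write $\Exc(B)$ for the mean over $B$ of $|Dw-\avg_BDw|^2$. The next lemma is a version of the theory of Evans \cite{Ev} which needs no growth assumptions.

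\begin{lem}\label{evans}
\emph{(i)} If $w_j$ are $(L,\nu_j)$-minimizers in $B$, $\nu_j\to0$, and $w_j\to w$ uniformly, then $w$ is an $(L,0)$-minimizer and $Dw_j\to Dw$ in $L^2(B)$.

\emph{(ii)} There are $\tau\in(0,1/8)$, $\varepsilon_1>0$, and $C$, depending on $L,K,h,\lambda$, such that every $(L,\nu)$-minimizer in $B_R$ with $\Exc(B_R)\le\varepsilon_1$ satisfies
\[
\Exc(B_{\tau R})\le\tau\Exc(B_R)+C\nu .
\]
\end{lem}

\begin{proof}
(i) Glue a competitor $w'$ for $w$ to $w_j$ across a thin annulus near $\partial B$ on which $w'=w$. The gradient there is at most $L+o(1)$. Letting the annulus shrink, we get $\limsup\int W_0(Dw_j)\le\int W_0(Dw')$. Minimality follows by lower semicontinuity. Taking $w'=w$ and using the lower semicontinuity of $\int W_0-c|F|^2$, we get strong convergence.

(ii) Take $R=1$, and suppose the claim fails for a given $\tau$. Then there are $w_j$ violating it with $\varepsilon_j^2=\Exc(B_1)\to0$ and $\nu_j=o(\varepsilon_j^2)$. We may assume that the integrands converge. Let $\ell_j$ be the affine map with the same mean and mean gradient as $w_j$, and assume that $D\ell_j\to F_0$ and $(w_j-\ell_j)/\varepsilon_j\rightharpoonup u$ in $H^1$.

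Comparison with $w_j+t\varepsilon_j\phi$, for test functions $\phi$, shows that $u$ solves the constant coefficient elliptic system $\dv(D^2W_0(F_0)Du)=0$. If $\ell$ is the first order Taylor polynomial of $u$ at $0$, the functions $u_j=w_j-\ell_j-\varepsilon_j\ell$ therefore satisfy
\[
\limsup\varepsilon_j^{-2}\int_{B_{2\tau}}|u_j|^2\le C\tau^6 .
\]
Being uniformly Lipschitz, they also tend to zero uniformly.

Let $\zeta$ be a cutoff between $B_t$ and $B_{t'}$, where $\tau\le t<t'\le2\tau$. Apply strong quasiconvexity at $D\ell_j+\varepsilon_jD\ell$ to $\zeta u_j$, and compare $w_j$ with $w_j-\zeta u_j$. For large $j$, all gradients involved are below $4L$. With $P(t)=\int_{B_t}|Du_j|^2$, we obtain
\[
P(t)\le C\big(P(t')-P(t)\big)+\frac C{(t'-t)^2}\int_{B_{2\tau}}|u_j|^2+C\nu_j .
\]
Add $CP(t)$ to both sides and iterate $N$ times along radii with geometrically decreasing gaps. For some $c_1<1$, every fixed $N$, and large $j$, this gives
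\[
P(\tau)\le c_1^NP(2\tau)+C\tau^{-2}\int_{B_{2\tau}}|u_j|^2+C\nu_j,
\]
with $C$ independent of $N$ and $\tau$. Hence $\limsup\varepsilon_j^{-2}\Exc(B_\tau)\le C\tau^2$, a contradiction for small $\tau$.
\end{proof}

Iterating (ii) and applying Campanato's criterion, we find $\varepsilon_2>0$ such that $(L,0)$-minimizers in $B_R$ satisfy
\begin{equation}\label{eps}
\Exc(B_R)\le\varepsilon_2\quad\Longrightarrow\quad R^{1/4}[Dw]_{C^{1/4}(B_{R/2})}\le C .
\end{equation}
A Lipschitz minimizer of $\F_W$ is, on each small disc $B_R(x)$, an $(L,CR)$-minimizer of the integrand frozen at $(x,v(x))$. Thus \eqref{eps} holds for it as well, when $R$ is below a uniform threshold.

\begin{lem}\label{liou}
If $w:\R^2\to\R^2$ is an $(L,0)$-minimizer in every disc, then $w$ is affine.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the class of such maps. It is invariant under translations and under $w\mapsto R^{-1}w(R\,\cdot)$. By Lemma \ref{evans}, it is compact in $H^1_{\rm loc}$ modulo constants. Call a point \emph{regular} if $w$ is smooth near it, and \emph{singular} otherwise. By \eqref{eps} and (M), almost every point is regular, and limits of singular points along convergent sequences in $\mathcal C$ are singular. After a linear change of the target, we compute as if $\Theta=\Id$.

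\emph{Step 1: an extremal map.} Suppose that $\mathcal C$ has nonaffine elements. Let $Z_*>0$ be the supremum of $\operatorname{ess\,sup}Z$ over them. Choose nonaffine $w_j$ and regular points $x_j$ at which $Z$ tends to $Z_*$.

The excess of $w_j$ on $B_R(x_j)$ tends to $0$ with $R$. By \eqref{eps}, it exceeds $\varepsilon_2$ for large $R$. So we can translate and rescale to arrange that $x_j=0$ and $\Exc(B_1)=\varepsilon_2$. A subsequence converges, in $C^1$ near $0$, to a nonaffine $w\in\mathcal C$ with $Z\le Z_*$ a.e.\ and $Z(0)=Z_*$.

Let $\mathcal O$ be the component of the regular set containing $0$. By Proposition \ref{diff} and the strong maximum principle, $Dw$ is a constant matrix $F_0$ on $\mathcal O$. All points of $\partial\mathcal O$ are singular.

\emph{Step 2: a one-sided inequality.} Inner variations show that the symmetric tensor $\mathbf T=\omega_0(Dw^TDW_0(Dw)-W_0\,\Id)$ is divergence free. So $\cof\mathbf T=D^2\Psi$ for some $\Psi\in C^{1,1}$. This stress function was used for minimal graphs in \cite{HMT}. From \eqref{W} and \eqref{ids}, we compute
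\[
D^2\Psi=\Pi(Z)\,\Id-\lambda(Z)\,Dw^TDw,\qquad \Pi(s)=s\lambda(s)+A(s).
\]
Let $\lambda_*=\lambda(Z_*)$. For a unit vector $\mu$, define the Lipschitz function
\[
\xi=\left(\Pi(Z_*)+\lambda_*|F_0\mu|^2\right)x\cdot\mu-\partial_\mu\Psi-2\lambda_*F_0\mu\cdot w .
\]
Then
\[
\partial_\mu\xi=\Pi(Z_*)-\Pi(Z)-(\lambda_*-\lambda(Z))|\partial_\mu w|^2+\lambda_*|\partial_\mu w-F_0\mu|^2 .
\]
Since $\Pi'=\lambda+2s\lambda'$ and $|\partial_\mu w|^2\le2Z\le2Z_*$, we conclude that
\begin{equation}\label{mono}
\partial_\mu\xi\ge|\partial_\mu w-F_0\mu|^2\quad\text{a.e.}
\end{equation}
On the connected set $\mathcal O$, $\xi$ is affine and $\partial_\mu\xi=0$. After subtracting this affine function, we have $\xi=0$ on $\mathcal O$, and \eqref{mono} still holds.

\emph{Step 3: continuation.} Join two points of $\mathcal O$ by a segment, of direction $\mu$. Integrating \eqref{mono} along nearby parallel segments gives $\partial_\mu w=F_0\mu$ in a neighborhood of the segment. Hence $w$ is affine there, and $\mathcal O$ is convex.

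Since $w$ is not affine, $\partial\mathcal O$ has a point with a tangent line. Blowing up there, we obtain $w'\in\mathcal C$ with $Z\le Z_*$. In suitable coordinates, $w'=F_0x$ on $\{x_2<0\}$, and every point of $\{x_2=0\}$ is singular.

Apply Step 2 to $w'$ and this half-plane, with $\mu=(1,0)$. Then $|\xi|\le C|x_2|$, so $\partial_1w'-F_0\mu$ is square integrable on every horizontal strip. A sequence of horizontal translates of $w'$ therefore converges, modulo constants, to some $w''\in\mathcal C$ of the form $F_0x+g(x_2)$. Here $g=0$ for $x_2<0$, and the origin is singular.

The Euler--Lagrange equation says that the second column of $DW_0(Dw'')$ is constant. By strict rank-one convexity, $g=0$. So $w''$ is affine, a contradiction.
\end{proof}

\begin{prop}\label{lipsm}
Locally Lipschitz local minimizers of $\F_W$ are smooth.
\end{prop}

\begin{proof}
By Lemma \ref{evans}(i), blow-ups at any point converge strongly, along a subsequence, to a map as in Lemma \ref{liou}. The limit is affine, so the excess is small at some small scale. Now apply \eqref{eps} and (M).
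\end{proof}

\subsection{The approximating problems}
Let $\delta\in(0,1/2]$ be a small absolute constant. For $j\ge1$, put
\[
h_j(y)=j^2\left(\sqrt{1+y^2/j^2}-1\right).
\]
Then $|h_j'|\le j$, $|y|h_j''\le j$, and $h_j(y)$ increases to $y^2/2$. Let $\lambda_j$ be admissible, equal to $1$ on an interval $[0,M_j]$ and to $\Lambda=j/\delta$ near infinity. The corresponding integrand $W_j$ satisfies
\begin{equation}\label{Wj}
e+h_j(I)\le W_j\le2\Lambda e,\qquad W_j=e+h_j(I)\ \text{ if }e+\tfrac12I^2\le M_j .
\end{equation}
For large gradients, $W_j$ agrees with a convex function. We exploit this in the spirit of Chipot and Evans \cite{CE}. Since the convex model is not uniformly elliptic, we use a subharmonic function in place of excess decay.

\begin{prop}\label{lip}
A minimizer $v$ of $\F_{W_j}$ in a disc is locally Lipschitz.
\end{prop}

\begin{proof}
Constants in this proof may depend on $j$. On small discs,
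\[
\int_{B_R}|Dv|^2\le CR\int_{\partial B_R}|Dv|^2+CR^2 .
\]
Indeed, this is trivial if $R\int_{\partial B_R}|Dv|^2$ is not small. Otherwise it follows from \eqref{Wj}, by comparison with the projection to $\Sp$ of the harmonic extension. By Morrey's lemma, $v\in C^{2\varsigma}_{\rm loc}$ for some $\varsigma>0$.

Fix a point, taken to be $0$, and a chart with $v(0)=0$ and $G(0,0)=\Id$. All estimates below are locally uniform in the point. For $|F|\ge L$, with $L$ large, the frozen integrand equals $\omega_0^{-1}\Lambda W^\infty$ up to an additive constant, where
\[
W^\infty(F)=\tfrac12|F|^2+H(\det F),\qquad H(y)=\Lambda^{-2}h_j(\Lambda\kappa_0y).
\]
We have $|H'|\le\delta$, $|yH''|\le\delta$, and $0\le H''\le1$. In particular $D^2W^\infty\ge\frac12\Id$.

\emph{Step 1: the convex model.} Let $w$ minimize $\int_{B_R}W^\infty(Dw)$ with $w=v$ on $\partial B_R$. Projection onto a disc does not increase this energy, so $|w|\le CR^{2\varsigma}$ by uniqueness. The equation for $w$ is
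\[
\Delta w+\dv\big(H'(\det Dw)\cof Dw\big)=0.
\]
For small $\delta$, the perturbation theorem of Meyers \cite{Me} gives $Dw\in L^6_{\rm loc}$. Since $|D^2W^\infty|\lesssim1+|F|^2$, difference quotients then give $w\in W^{2,2}_{\rm loc}$.

Define $N(F)\geq0$ by $N^2=\frac12|F|^2+yH'(y)-H(y)$, where $y=\det F$. The function $N$ is Lipschitz and comparable to $|F|$. The equation gives $\nabla N(Dw)^2=\frac12\nabla|Dw|^2-Dw^T\Delta w$. Hence, in distributions,
\[
\Delta N(Dw)^2=|D^2w|^2-|\Delta w|^2 .
\]
In the notation of the proof of Proposition \ref{diff}, we have $p+p'=-H''b(bp+aq)$. So the right-hand side is
\[
2\left((1+H''b^2)p^2+H''ab\,pq+q^2\right)\geq p^2+q^2,
\]
plus the corresponding barred expression. Also $|\partial_1N(Dw)|\lesssim|p|+|q|$. Thus $\Delta N(Dw)^2\ge c|\nabla N(Dw)|^2$. Put
\[
\tilde y^2=\avg_{B_{R/2}}N(Dw)^2,\qquad d=\int_{B_{R/2}}|\nabla N(Dw)|^2.
\]
The mean value formula now gives
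\begin{equation}\label{mean}
\tilde y^2+cd\le\avg_{B_R}N(Dw)^2 .
\end{equation}

\emph{Step 2: comparison.} Let $y(R)^2=\avg_{B_R}N(Dv)^2$ and $\varepsilon^2=\avg_{B_R}|Dv-Dw|^2$. Let $m(R)$ be the proportion of $B_R$ on which $|Dv|<L_1$, where $L_1>L$ will be fixed shortly.

Freezing the coefficients costs $CR^{2\varsigma}(1+y(R))^2$ in the mean energy. Replacing the frozen integrand by $W^\infty$ costs a constant times the proportions of the sets $\{|Dv|<L\}$ and $\{|Dw|<L\}$. The second proportion is at most $m(R)+\varepsilon^2/(L_1-L)^2$. For $L_1$ large, the minimality of $v$ and the uniform convexity of $W^\infty$ therefore imply
\begin{equation}\label{comp}
\varepsilon\le C\sqrt{m(R)}+CR^\varsigma(1+y(R)).
\end{equation}

\emph{Step 3: iteration.} Suppose that $\tilde y\ge y_*$, a large constant, and let $g=\min(d/\tilde y,\tilde y)$. From \eqref{mean} and the triangle inequality,
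\[
y(R/2)+cg\le y(R)+C\varepsilon .
\]
At a point where $|Dv|<L_1$, either $N(Dw)<\tilde y/4$ or $|Dv-Dw|\ge c\tilde y$. The first set has proportion at most $C(g/\tilde y)^2$ in $B_{R/2}$. This is trivial if $d\ge c\tilde y^2$. Otherwise the mean of $N(Dw)$ exceeds $\tilde y/2$, and the bound follows from the $L^4$ Poincar\'e--Sobolev inequality. Hence
\[
\sqrt{m(R/2)}\le C(g+\varepsilon)/\tilde y .
\]

Set $\mathcal Y=1+y+C_2\sqrt m$. Choosing first $C_2$ and then $y_*$ large, and using \eqref{comp}, we get $\mathcal Y(R/2)\le(1+CR^\varsigma)\mathcal Y(R)$. If instead $\tilde y<y_*$, then $\mathcal Y(R/2)\le C+CR^\varsigma\mathcal Y(R)$. It follows that $\mathcal Y(2^{-i}R)$ is bounded in $i$. So $Dv$ is locally bounded at its Lebesgue points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
Let $v$ minimize $\F$ on a small disc $B=B_R$. Take $\tilde v\in C^\infty(\overline B;\R^3)$ with $|\tilde v|\le1$. By \eqref{Wj} and dominated convergence, we can choose $M_j$ so that $\F_{W_j}(v)\le\F(v)+1/j$ on $B$.

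Let $v_j$ minimize $\F_{W_j}(w)+\|w-\tilde v\|_{L^2(B)}^2$ among $\Sp$-valued maps with the trace of $v$. It exists because nonnegative quasiconvex Carath\'eodory integrands of quadratic growth are weakly lower semicontinuous in $H^1$ \cite{AF}. The added term is a smooth potential, and $K$ is independent of $\tilde v$. By Propositions \ref{lip} and \ref{lipsm}, $v_j$ is smooth.

Recall that $Z\le W_j$. If $R$ is small enough, independently of $\tilde v$, minimality gives $\int_BZ\le\varepsilon_0$ for $v_j$ when $j$ is large. By Proposition \ref{grad}, the $v_j$ are then Lipschitz on $B_{R/2}$, uniformly in $j$ and $\tilde v$.

Let $v'$ be a weak limit. We apply lower semicontinuity to $e+h_i(I)$, which is at most $W_j$ for $j\ge i$, and let $i\to\infty$. This gives
\[
\F(v')+\|v'-\tilde v\|_{L^2}^2\le\F(v)+\|v-\tilde v\|_{L^2}^2 .
\]
Since $\F(v)\le\F(v')$, we get $\|v'-\tilde v\|_{L^2}\le\|v-\tilde v\|_{L^2}$. Letting $\tilde v\to v$ in $L^2$ shows that $v$ is Lipschitz on $B_{R/2}$. By Proposition \ref{lipsm}, it is smooth there.
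\end{proof}

\subsection{Existence and continuity of the symmetric minimizer}
We first check that
\begin{equation}\label{upper}
\inf\{\E(v):v\in\mathcal X_k,\ \deg v=1\}<57k .
\end{equation}
In both test maps below, the sign of the azimuth is chosen to make the degree $1$.

For $k\ge3$, use polar coordinates $(s,\psi)$ centered at $(k,0)$. Let $v$ have polar angle $\theta=\pi(1-s/2)_+$ and azimuth $\pm\psi$. The means of $r$ and $1/r$ on the circle of radius $s$ are $k$ and $(k^2-s^2)^{-1/2}$. Since $\int_0^\pi t^{-1}\sin^2t\,dt\le2$,
\[
\E(v)\le k\left[\pi\Big(\frac{\pi^2}2+2\Big)+\frac{\pi^3}2+\frac{3\pi}{\sqrt5}\Big(1+\frac{\pi^2}4\Big)\right]<52k .
\]

For $k=1,2$, use toroidal coordinates
\[
(r,z)=\frac{\ell\,(\sin s,\ \cos s\sin\psi)}{1-\cos s\cos\psi},\qquad 0<s\le\frac\pi2,
\]
and take $\theta=2s$ and azimuth $\pm\psi$. Then $\E=4\pi\big[\ell(2k^2+4)/3+(k^2+1)/\ell\big]$. The minimum over $\ell$ is $16\pi<57$ for $k=1$, and $8\pi\sqrt{20}<114$ for $k=2$. This proves \eqref{upper}.

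Let $v_j$ be a minimizing sequence with $\E(v_j)\le57k$. By Proposition \ref{elem}(ii), $\int\chi(v_j)|J_j|<3$. By Proposition \ref{elem}(i), there is a constant $L$ such that every interval $[2iL,(2i+1)L]$, $i\in\mathbb Z$, contains the height of a horizontal line on which $f_j\le\tau_0$.

These lines cut $\Hp$ into strips whose degrees are integers. The degrees sum to $1$, and their absolute values sum to less than $3$. So one strip has degree $1$ and all the others have degree $0$. We translate in $z$ so that the distinguished strip has index $0$.

Along a subsequence, the heights converge, $v_j\rightharpoonup v$ in $H^1_{\rm loc}$, and $J_j\rightharpoonup J$ in $L^2_{\rm loc}$, by the weak continuity of minors. The tail bounds in Proposition \ref{elem}(ii) show that the degree of each strip passes to the limit. Hence $\deg v=1$. By lower semicontinuity and \eqref{trace}, $v$ belongs to $\mathcal X_k$ and is a minimizer.

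Now let $v$ be any minimizer. On a sufficiently small disc, both $v$ and any competitor of smaller energy have $\int\chi|J|<1/2$. The integer $\deg v$ is thus unchanged by such a replacement, and $v$ is a local minimizer. By Theorem \ref{planar}, $v$ is smooth in $\Hp$.

The left-hand side of \eqref{EL} is equivariant, tangent to $\Sp$, and orthogonal to all equivariant variations. It therefore vanishes away from the axis. By (M), $U$ is analytic there.

\begin{lem}\label{max}
Let $D$ be one of the two parts of $\Hp$ cut out by a line as in Proposition \ref{elem}(i), on which $f\le\tau\le\tau_0$. If $\int_D\chi(v)|J|<1$, then $f\le\tau$ in $D$.
\end{lem}

\begin{proof}
Let $1-\cos\theta_0=\tau$. In $D$, keep the azimuth of $v$ and replace $\theta$ by $\min(\theta,\theta_0,\pi-\theta)$. The degree of $D$ is zero before and after this change, and no term in \eqref{red} increases. If $f>\tau$ somewhere in $D$, then $\{\theta_0<\theta<\pi-\theta_0\}$ meets $D$ in a nonempty open set. On that set $\sin^2\theta$ strictly decreases, contradicting minimality.
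\end{proof}

We apply the lemma to lines with $\sup f\to0$ and $r\to0$, $r\to\infty$, or $z\to\pm\infty$. It shows that $f\to0$ uniformly in each of these limits. Thus $U$ is continuous on $\R^3\cup\{\infty\}$. The Hopf invariant of a map of the form \eqref{ans} is $\pm k\deg v$, a standard fact \cite{KR,GH}. This proves Theorem \ref{main}(i).

\subsection{Behavior near the axis}
Let $\E(s)$ denote the energy of $v$ in $\{r<s\}$. By \eqref{upper} and Proposition \ref{elem}(ii), there is an absolute constant $\delta_0>0$ such that $\int_{r<\delta_0k}\chi(v)|J|<1$. Choose a vertical line in $\{s<r<2s\}$ which carries at most the average energy. Proposition \ref{elem}(i) and Lemma \ref{max} then give
\begin{equation}\label{sup}
\sup_{r<s}f\le\frac{\E(2s)}{ks},\qquad\text{provided that }2s\le\delta_0k\ \text{ and }\ \frac{\E(2s)}{ks}\le\tau_0 .
\end{equation}

Next, we turn a bound on $\theta$ into decay of the energy. Let $2\le N\le k$, and suppose that $f\le\tau_0$ and $\theta\le s/N$ in $\{r<s\}$. Let $\zeta(r)$ vanish for $r\le s-s/N$, equal $1$ for $r\ge s$, and be linear in between. Let $\hat v$ have the azimuth of $v$ and polar angle $\zeta\theta$. Then $\hat v\in\mathcal X_k$ and $\deg\hat v=1$. In the transition layer, $\theta|\zeta'|\le1$ and
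\[
|\nabla\hat v|\le|\nabla v|+\theta|\zeta'|,\qquad|\hat J|\le|J|+|\nabla v|,\qquad
|\nabla\hat f|\le|\nabla f|+\sin\theta .
\]
In addition, $r\theta^2|\zeta'|^2\lesssim N^2r^{-1}\sin^2\theta\le k^2r^{-1}\sin^2\theta$. So the energy density of $\hat v$ in the layer is at most $C_0\ee$, with $C_0>1$ absolute. By minimality, $\E(s)\le C_0\big(\E(s)-\E(s-s/N)\big)$, that is,
\[
\E(s-s/N)\le(1-C_0^{-1})\,\E(s).
\]
Fix an even integer $N$ with $(1-C_0^{-1})^{N/2}\le2^{-5}$. Applying the last estimate $N/2$ times, we conclude that, for $k\ge N$,
\begin{equation}\label{decay}
f\le\tau_0\ \text{ and }\ \theta\le\frac s{2N}\ \text{ in }\{r<s\}\quad\Longrightarrow\quad\E(s/2)\le2^{-5}\E(s).
\end{equation}

Let $s_i=2^{-i}\delta_0k$. We claim that, if $k$ is large, then
\[
\E(s_i)\le57k\,2^{-5(i-1)}\qquad\text{for all }i\ge0 .
\]
This is clear for $i=0,1$. Assume it up to some $i\ge1$. Then $\E(s_{i-1})/(ks_i)\le C2^{-4i}/k$, with $C$ absolute. For $k$ larger than an absolute constant $k_0$, \eqref{sup} therefore gives
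\[
f\le\tau_0\quad\text{and}\quad\theta\le C2^{-2i}k^{-1/2}\le\frac{s_i}{2N}\qquad\text{in }\{r<s_i\}.
\]
By \eqref{decay}, the claim holds for $i+1$. Hence, for $k\ge k_0$ and small $s$,
\begin{equation}\label{rate}
\E(s)\le C_ks^5,\qquad\sup_{r<s}\theta\le C_ks^2 .
\end{equation}

It remains to pass from \eqref{rate} to the gradient. For small $s$ and any $z_0$, let $y$ be the $\R^2$-valued map formed by the first two components of
\[
s^{-1}v(sx_1,z_0+sx_2),\qquad x\in B=B_{1/2}((1,0)).
\]
By \eqref{rate}, $|y|\le C_ks$. Put $a_s=(1-s^2|y|^2)^{-1/2}$. In these variables, $s^{-3}\E$ has the density
\[
\frac{x_1}2\left(|Dy|^2+s^2a_s^2|y\cdot Dy|^2+a_s^2(\det Dy)^2\right)+\frac{k^2}{2x_1}\left(|y|^2+a_s^2|y\cdot Dy|^2\right).
\]
This is a functional of the form \eqref{F} on the disc $\{|y|<1\}$, with $K$ independent of $s$ and $z_0$. The map $y$ is a smooth minimizer, and its energy in $B$ is $O(s^2)$.

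By Proposition \ref{grad}, $Dy$ is uniformly bounded on a smaller concentric disc. As $\|Dy\|_{L^2(B)}\to0$, \eqref{eps} gives a uniform $C^{1/4}$ bound for $Dy$ near the center. Consequently $Dy(1,0)\to0$ as $s\to0$, uniformly in $z_0$. In other words, $\nabla v\to0$ uniformly as $r\to0$. By \eqref{rate}, also $r^{-1}|\partial_\varphi U|=kr^{-1}\sin\theta\to0$.

Thus $U\in C^1(\R^3)$, with $\nabla U=0$ on the axis. The axis has codimension two and the fluxes in the Euler--Lagrange system are locally bounded, so $U$ is a weak solution across it. In charts, the integrand in \eqref{E} is analytic and satisfies the strict Legendre--Hadamard condition. By (M), $U$ is a real analytic solution of \eqref{EL} on $\R^3$. This proves Theorem \ref{main}(ii).\qed

\end{document}
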